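# Orbit closures, invariant measures and spectral gap on representation varieties of surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be the fundamental group of a closed oriented surface whose genus is large compared with the dimension of a compact Lie group $G$. We classify all orbit closures and all invariant probability measures for the mapping class group action on $\mathrm{Hom}(\pi,G)/G$. The ergodic measures are exactly the volume measures of representation varieties of closed subgroups of $G$. For connected $G$, an orbit is dense in its component if and only if the representation has dense image. This solves a problem of Goldman in large genus. We also prove that the action has a spectral gap; for $SU(2)$ this holds in every genus $g\ge2$.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g\ge 2$, with $\pi=\langle a_1,b_1,\dots,a_g,b_g\mid q\rangle$ and $q=\prod[a_i,b_i]$. For a compact Lie group $G$, not necessarily connected, put
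$$X(G)=\mathrm{Hom}(\pi,G)=q^{-1}(1)\subset G^{2g}.$$
Mulase and Penkava [MP] study the volume $\delta(q(x))\,dx$ on $X(G)$ and ask whether it is intrinsic to the group $\pi$. For connected semisimple $G$ it is, up to a constant, the lift of the symplectic volume on $X(G)/G$ computed by Witten [W].

The volume is preserved by the group $\Gamma$ of orientation-preserving automorphisms of $\pi$. This group acts on $X(G)/G$ through the mapping class group $\mathrm{Mod}$. We show that in large genus this invariance characterizes the volume.

### Previous results

- For connected $G$, the volume on each component of $X(G)/G$ is ergodic (Goldman [G3], Pickrell–Xia [PiX]). So almost every orbit is dense in its component.
- Goldman [G4, Problem 2.7] asked for a necessary and sufficient condition for an individual orbit to be dense. This was answered for $SU(2)$ by Previte–Xia [PrX] and for tori by Bouilly–Faraco [BF].
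- In higher rank, Landesman–Litt [LL] gave a partial answer by classifying the *finite* orbits in large genus.
- Orbit closures and invariant measures have been classified for $\mathrm{Aut}(F_n)$ acting on $G^n$ with $n$ large [CDM], and for Deroin–Tholozan representations of punctured spheres [BFM, DT].

I know of no such classification for closed surfaces and a simple group of rank at least 2. Nor do I know of a spectral gap theorem for a closed surface and a non-abelian $G$.

### New results

Let $H$ be a compact Lie group with Lie algebra $\mathfrak h$. Let $X^s(H)$ be the set of $\rho\in X(H)$ such that $\rho(\pi)$ meets every component of $H$ and $\mathfrak h^{\rho(\pi)}=\mathfrak h^H$. This is a manifold with finitely many components. It contains all representations with dense image and carries a finite volume measure $\mu_H$ (see §3).

Let $\kappa$ be the order of the group of automorphisms that $H$ induces on the centre of $\mathfrak h$. We say that $g$ is **large for $H$** if
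$$g\ge\max\{d^2+3,\ (d+1)\kappa\},\qquad d=\dim H .$$
If $H$ is connected or $\mathfrak h$ is semisimple, then $\kappa=1$ and the condition is $g\ge d^2+3$. In general $\kappa\le 3^{d^2}$ by Minkowski's lemma. Hence every genus above an explicit bound depending on $\dim G$ is large for all closed subgroups of $G$.

For $\rho\in X(G)$, let $H_\rho$ be the closure of $\rho(\pi)$. Let $\mathcal U(\rho)$ be the union of the components of $X^s(H_\rho)$ that meet $\Gamma\rho$.

**Theorem A (orbit closures).** *If $g$ is large for $H_\rho$, then $\overline{\Gamma\rho}=\overline{\mathcal U(\rho)}$. If $H_\rho$ is also connected, this is the connected component of $\rho$ in $X(H_\rho)$.*

**Theorem B (invariant measures).** *Let $\nu$ be an ergodic $\Gamma$-invariant probability measure on $X(G)$. Then $H_\rho$ is almost surely equal to a fixed group $H$. If $g$ is large for $H$, then $\nu$ is the normalized restriction of $\mu_H$ to some $\mathcal U(\rho)$ with $H_\rho=H$. Conversely, all these restrictions are ergodic.*

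Projecting to $X(G)/G$ gives the corresponding classifications for $\mathrm{Mod}$.

**Corollary.** *Let $G$ be connected and $g\ge(\dim G)^2+3$. The $\mathrm{Mod}$-orbit of $[\rho]$ is dense in its component of $X(G)/G$ if and only if $\rho(\pi)$ is dense in $G$. On each component, the normalized volume is the only invariant probability measure carried by representations with dense image.*

Some bound on the genus is necessary. Quantum representations give finite orbits with infinite image in projective unitary groups [KS]. We do not claim that our bound is sharp.

**Theorem C (spectral gap).** *Let $G$ be connected. Suppose that $g>\dim G$, or that $G=SU(2)$ and $g\ge 2$ is arbitrary. For each component $\mathcal X$ of $X(G)/G$, the representation of $\mathrm{Mod}$ on the mean-zero functions $L^2_0(\mathcal X)$ has no almost invariant vectors.*

By [Ro], the normalized volume is then the only invariant mean on $L^\infty(\mathcal X)$.

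### Method and credit

The main idea is that the Hodge volume of an invariant subvariety is a plurisubharmonic function on the moduli space of curves. It is therefore constant, and this determines the tangent spaces of the subvariety. An averaged version of the same argument shows that Dehn twists act irreducibly on the tangent space. That upgrades Zariski density of orbits to density.

Subharmonicity of Hodge norms is familiar from Teichmüller dynamics [Fo, Fi]. Lemma 2.2(b), and the idea of recovering a bundle from its period map, come from Landesman–Litt–Sawin [LLS]. Twist flows are used as in [G3, GX, PrX]. A related use of microlocal analysis appears in [DD].

The one deep external input to Theorems A and B is the following.

**Theorem** [LL, Theorem 1.2.1]. *If the conjugacy class of $\tau:\pi\to GL_r(\mathbb C)$ has finite $\mathrm{Mod}$-orbit and $r<\sqrt{g+1}$, then $\tau$ has finite image.*

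## 2. Parallel subspaces

Let $V$ be a real orthogonal representation of $\pi$ of rank $r$. Write $H^1(V)=H^1(\Sigma;V)$. It carries the symplectic cup product $\omega$, and it is nonzero if $V\neq0$.

A point $\sigma$ of Teichmüller space $\mathcal T$ gives a Riemann surface with canonical bundle $K$. It also gives a flat holomorphic bundle $E$ with fibre $V\otimes\mathbb C$ and a nondegenerate bilinear form $(\ ,\ )$. Every $v\in H^1(V)$ is the class of $\mathrm{Re}\,v^\sigma$ for a unique $v^\sigma\in H^0(K\otimes E)$. This defines a complex structure $J_\sigma$ on $H^1(V)$. The $L^2$ product of harmonic forms defines the Hodge inner product $\langle\ ,\ \rangle_\sigma$, which is compatible with $\omega$.

We use three standard facts.

- **(H1)** The period map from $\mathcal T$ to the Siegel space of $\omega$-compatible inner products is holomorphic.
- **(H2)** The derivative of $\langle v,w\rangle_\sigma$ along a Beltrami differential $\beta$ is a fixed nonzero multiple of $\mathrm{Re}\int\beta\,(v^\sigma,w^\sigma)$. This is the first variation of the Dirichlet energy.
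- **(H3)** For $v\ne0$, the function $\log|v|_\sigma$ is 1-Lipschitz for the Teichmüller metric.

Fix $\sigma_0\in\mathcal T$. For a real subspace $W\subset H^1(V)$ put
$$h_W(\sigma)=\tfrac12\log\frac{\det\langle\ ,\ \rangle_\sigma|_W}{\det\langle\ ,\ \rangle_{\sigma_0}|_W}.$$
By (H3) this function is $(\dim W)$-Lipschitz. Call $W$ **parallel** if $h_W$ is pluriharmonic.

**Lemma 2.1.** *The function $h_W$ is plurisubharmonic. If $W$ is parallel, then for every $\sigma$ the quadratic differential $(w^\sigma,w'^\sigma)$ vanishes for all $w\in W$ and all $w'$ in the Hodge complement $W^\perp$.*

*Proof.* The geodesics of Siegel space through an inner product $b$ have the form $b_t=b(e^{tA}\cdot,\cdot)$, with $A$ symmetric for $b$. Let $P$ be the $b$-orthogonal projection onto $W$. Then
$$\frac{d^2}{dt^2}\Big|_{0}\log\det(b_t|_W)=\mathrm{tr}(PA^2P)-\mathrm{tr}\big((PAP)^2\big)=\|(1-P)AP\|^2 .$$
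Siegel space is Kähler. So by (H1), the Laplacian of $h_W$ on a holomorphic disc is half the sum of two such terms, one for each coordinate direction. It is therefore nonnegative.

If it always vanishes, then $(1-P)AP=0$ for every $A$ in the image of the derivative of the period map. By (H2), $\mathrm{Re}\int\beta\,(w^\sigma,w'^\sigma)=0$ for all $\beta$. ∎

**Lemma 2.2.**
*(a) Every subbundle $U$ of a flat unitary bundle satisfies $h^0(K\otimes U)\le g\operatorname{rk}U$.*

*(b) [LLS] If $g\ge2r+2$, then $K\otimes E$ is globally generated for some $\sigma$.*

*Proof.* (a) Each Harder–Narasimhan quotient $Q$ of $K\otimes U$ is semistable of slope at most $2g-2$. Twist $Q$ by an effective divisor so that its slope lies in $(2g-2,2g-1]$. This does not decrease $h^0$, and it makes $h^1$ vanish. Riemann–Roch gives $h^0(Q)\le g\operatorname{rk}Q$.

(b) It suffices to show that each irreducible unitary summand $F$ of $E$ has the property outside a proper analytic subset of $\mathcal T$. The trivial summand has it for all $\sigma$. Let $F$ be nontrivial, of rank $n\le r$. Then $K\otimes F$ is generated at $x$ if and only if $H^0(F^*(x))=0$.

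The bad pairs $(\sigma,x)$ form an analytic subset of the universal curve, and its image in $\mathcal T$ is analytic. Suppose this image is all of $\mathcal T$. Over some open set there are then holomorphic families of points $x(\sigma)$ and nonzero sections $s_\sigma\in H^0(F^*(x(\sigma)))$. Fix one member $(\sigma,x,s)$.

Deform $\sigma$ by a smooth Beltrami differential $\beta$ vanishing near $x$. In a fixed local coordinate, $x(\sigma)$ moves with a velocity $c(\beta)$ that is complex linear in $\beta$. If $c(\beta)=0$, the derivative $\dot s$ has at most a simple pole at $x$, and $\bar\partial\dot s=\beta\,\partial s$. For $w\in H^0(K\otimes F(-x))$, the form $\dot s(w)$ is then smooth. Stokes' theorem gives $\int\beta\,\partial s(w)=0$.

Hence the map $w\mapsto\partial s(w)$ has rank at most one. Its kernel lies in $H^0(K\otimes U)$, where $U\subset F$ is the corank-one annihilator of $\partial s\neq0$. Riemann–Roch and (a) give
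$$n(g-2)\le 1+g(n-1).$$
So $g\le2n+1$, a contradiction. ∎

**Proposition 2.3.** *If $g\ge2r+2$, every parallel subspace is $H^1(V')$ for a subrepresentation $V'\subset V$.*

*Proof.* Choose $\sigma$ as in Lemma 2.2(b). Let $U_x,U'_x\subset E_x$ be the complex spans of the values of $w^\sigma$ for $w\in W$ and $w\in W^\perp$ respectively. Together they span $E_x$. By Lemma 2.1 they are orthogonal for $(\ ,\ )$, so $E_x=U_x\oplus U'_x$.

Both ranks are lower semicontinuous, hence constant. So $E=U\oplus U'$ holomorphically. Holomorphic endomorphisms of a flat unitary bundle are flat, so $U$ and $U'$ are flat subbundles.

The map $v\mapsto v^\sigma$ now identifies $W$ with $H^0(K\otimes U)$ and $W^\perp$ with $H^0(K\otimes U')$. These complex subspaces are therefore orthogonal for the Hermitian $L^2$ product. By global generation, $U'$ is the Hermitian complement of $U$. It is also the bilinear complement. Hence $U=\overline U$, so $U=V'\otimes\mathbb C$. ∎

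**Lemma 2.4.** *A $\mathrm{Mod}$-invariant Lipschitz plurisubharmonic function $\Phi$ on $\mathcal T$ is constant.*

*Proof.* The function descends to the level-3 moduli space, which is a smooth irreducible quasi-projective variety. Any two points lie in the image of a smooth connected algebraic curve. We may take this curve hyperbolic by removing points.

By Royden's theorem, holomorphic maps from the disc to $\mathcal T$ do not increase distances. So $\Phi=O(\log\log(1/|t|))$ at each puncture. Hence $\Phi$ extends subharmonically to the compactified curve, and it is constant there. ∎

We also use the following remark.

**(†)** If an average of locally uniformly bounded continuous plurisubharmonic functions is constant, then almost all of them are pluriharmonic. Indeed, for almost all of them the sub-mean inequality is an equality on a countable dense family of discs.

The group $\Gamma$ acts on the Borel space of pairs $(\tau,W)$, where $\tau\in\mathrm{Hom}(\pi,O(r))$ and $W\subset H^1(\tau)$.

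**Proposition 2.5.** *If $m$ is a finite $\Gamma$-invariant measure on such pairs, then $m$-almost every $W$ is parallel.*

*Proof.* Put $\Phi=\int h_W\,dm$. For $\varphi\in\Gamma$ we have
$$h_{\varphi W}(\varphi\sigma)=h_W(\sigma)-h_W(\varphi^{-1}\sigma_0).$$
Thus $\Phi(\varphi\sigma)-\Phi(\sigma)$ is independent of $\sigma$, and it defines a homomorphism $\mathrm{Mod}\to\mathbb R$. This homomorphism vanishes because $\mathrm{Mod}$ has finite abelianization. Now apply Lemma 2.4 and (†). ∎

## 3. The representation variety and twists

To prove Theorems A and B we may replace $G$ by the closure of the image. So **in §§3–6 we assume that $g$ is large for $G$.** Write $X=X(G)$ and $d=\dim G$. Let $D\subset X$ be the set of representations with dense image. The case $d=0$ is trivial, so let $d\geq1$. Note that $g\ge2d+2$.

Fix an invariant inner product on $\mathfrak g=[\mathfrak g,\mathfrak g]\oplus\mathfrak z$. Every $G$-submodule of $\mathfrak g$ is the sum of a submodule of $\mathfrak z$ and some of the minimal $G$-invariant ideals of $[\mathfrak g,\mathfrak g]$.

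### The smooth locus

The set $X$ is real algebraic. Each element of $\Gamma$ acts by the restriction of a polynomial automorphism of $G^{2g}$.

The rank of $dq$ at a tuple is the codimension of its centralizer [G1], so it is constant near $X^s$. Hence $X^s$ is a semialgebraic analytic manifold, open in $X$. Its tangent spaces are the cocycle spaces $Z^1(\pi,\mathfrak g)$, of dimension $(2g-1)d+\dim\mathfrak g^G$. Call a semialgebraic subset of $X$ **thin** if it has smaller dimension than this.

**Lemma 3.1.** *For each component $U$ of $X^s$, the set $U\cap D$ is connected and has full measure in $U$.*

*Proof.* There are countably many conjugacy classes of closed subgroups $L\subset G$. If $L\ne G$ meets every component of $G$, then $\dim L\le d-1$. The conjugates of $X(L)$ then form a semialgebraic set of dimension at most $2g(d-1)+d$. So $U\setminus D$ is a countable union of submanifolds of codimension at least $2g-2d\ge2$. ∎

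Let $X^\circ\subset X^s$ consist of those $\rho$ whose centralizer is $Z(G)$ and which satisfy $\mathrm{End}_\pi(\mathfrak g)=\mathrm{End}_G(\mathfrak g)$. This set is open, semialgebraic and $\Gamma\times G$-invariant, and it contains $D$. At its points, every $\pi$-submodule of $\mathfrak g$ is a $G$-submodule.

The quotient $M=X^\circ/G$ is a symplectic manifold with tangent spaces $(H^1(\mathfrak g_\rho),\omega)$ [G1]. We define $\mu=\mu_G$ as the $G$-invariant lift of its Liouville measure. Each $\sigma\in\mathcal T$ gives a Hodge metric on $M$, whose volume form is the Liouville form.

**Lemma 3.2.** *If $Y\subset X^\circ$ is a $G$-invariant semialgebraic submanifold, then $Y/G$ has finite Hodge volume. In particular $\mu$ is finite.*

*Proof.* Choose a semialgebraic set $Y'\subset Y$ meeting each $G$-orbit once. It is bounded, so it has finite volume in its dimension $\dim Y/G$. A fixed partition of unity turns cocycles into closed forms. This shows that $Z^1\to H^1$ has norm bounded independently of $\rho$. Apply the area formula to $Y'\to Y/G$. ∎

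### Generic elements

For $x\in G$, let $\mathfrak s(x)\subset\mathfrak g^x$ be the Lie algebra of $\overline{\langle x\rangle}$. Call $x$ **regular** if $\mathfrak g^x$ is abelian, and **generic** if $\mathfrak s(x)=\mathfrak g^x$.

If $T$ is a maximal torus of the centralizer of $x$, every element of $xG^0$ is conjugate into $xT$ [BtD, IV.4]. It follows that the regular elements are those minimizing $\dim\mathfrak g^x$ in their component. They form a Zariski open set. It also follows that the non-generic elements lie in countably many semialgebraic sets of dimension less than $d$. These sets are the conjugates of the cosets of proper subtori that contain the non-generic elements of $xT$.

Every automorphism of a nonzero semisimple Lie algebra fixes a nonzero vector. Consequently:

**(3.1)** If $x$ acts trivially on $\mathfrak z$, then $\mathfrak g^x$ generates $\mathfrak g$ as a $G$-module.

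**Lemma 3.3.** *Let $x_t$ be an analytic arc of regular elements. Let $\eta$ be the orthogonal projection of $\dot x_0x_0^{-1}$ to $\mathfrak g^{x_0}$.*

*(a) For all but countably many small $t$, the space $\mathfrak s(x_t)$ contains a conjugate of $\mathfrak s(x_0)+\mathbb R\eta$.*

*(b) If one $x_t$ is generic, then all but countably many are.*

*Proof.* Let $T=\exp\mathfrak g^{x_0}$. The map $(k,u)\mapsto kx_0e^uk^{-1}$ on $G\times\mathfrak g^{x_0}$ is a submersion at $(1,0)$. So for small $t$, the element $x_t$ is conjugate to $x_0e^{u(t)}$, where $u$ is analytic, $u(0)=0$ and $u'(0)=\eta$.

Choose $n\geq1$ with $x_0^n\in T$, and put $z_t=x_0^ne^{nu(t)}$. A character of $T$ kills $z_t$ either for all small $t$ or for only countably many. Hence, outside a countable set of $t$, the group $\overline{\langle z_t\rangle}$ contains every $z_{t'}$. This proves (a).

It also shows that, locally on the arc, $\dim\mathfrak s(x_t)$ equals its maximum outside a countable set. Connectedness gives (b). ∎

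### Twists

Let $\mathcal S=\Gamma a_1\subset\pi$. Its elements represent the nonseparating simple closed curves. For $\gamma\in\mathcal S$ write $\mathfrak t_\gamma=\mathfrak g^{\rho(\gamma)}$ and $\mathfrak s_\gamma=\mathfrak s(\rho(\gamma))$.

Choose standard generators with $a_1=\gamma$. If $z\in G$ commutes with $\rho(\gamma)$, define the *twist* $\rho^z$ by replacing $\rho(b_1)$ with $\rho(b_1)z$. The Dehn twist is the case $z=\rho(\gamma)$. Therefore

**(3.2)** $\rho^{\exp\xi}\in\overline{\Gamma\rho}$ for all $\xi\in\mathfrak s_\gamma$.

Let $p_\gamma:H^1(\mathfrak g_\rho)\to\mathfrak t_\gamma$ send a cocycle $u$ to the orthogonal projection of $u(\gamma)$. Define $c_\gamma:\mathfrak t_\gamma\to H^1(\mathfrak g_\rho)$ by
$$\omega(c_\gamma\xi,v)=\langle\xi,p_\gamma v\rangle.$$
Thus $c_\gamma\xi$ is Poincaré dual to $\gamma\otimes\xi$. Up to sign, it is the class of the velocity of $\rho^{\exp t\xi}$ [G2]. The maps $c_\gamma$ commute with $\mathrm{End}_G(\mathfrak g)$.

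Call $\gamma$ **admissible** for $\rho\in X^\circ$ if

1. $\rho(\gamma)$ acts trivially on $\mathfrak z$;
2. $c_\gamma$ is injective, or equivalently $y\mapsto y(\gamma)$ is a submersion $X^\circ\to G$ at $\rho$;
3. $\rho(\gamma)$ is regular.

These conditions on $\rho$ are Zariski open in $X^\circ$. Let $\mathcal C(\rho)$ be the set of admissible curves. The description of non-generic elements gives:

**(3.3)** The $\rho\in X^\circ$ for which some $\gamma$ satisfies (2), with $\rho(\gamma)$ not generic, lie in countably many thin sets.

**Lemma 3.4.** *For every $\rho\in X^\circ$, some $\gamma$ satisfies (1) and (2). Hence $\mathcal C(\rho)\neq\emptyset$ for $\mu$-almost every $\rho$.*

*Proof.* Choose $d+1$ disjoint subsurfaces of genus $\kappa$, each with one boundary component. Each contains $2\kappa$ simple loops that pairwise cross exactly once, at a common point. Two of these loops, say $x$ and $x'$, act in the same way on $\mathfrak z$. Then $x'x^{-1}$ is a nonseparating simple curve satisfying (1).

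The resulting curves $\gamma_0,\dots,\gamma_d$ have connected complement $\Sigma'$. The exact sequence
$$H^0(\Sigma';\mathfrak g)\to\bigoplus_i\mathfrak t_{\gamma_i}\to H^1(\Sigma;\mathfrak g)$$
shows that $\bigoplus c_{\gamma_i}$ has kernel of dimension at most $d$. So some $c_{\gamma_i}$ is injective. The last assertion follows from (3.3). ∎

## 4. Invariant algebraic sets

**Proposition 4.1.** *No thin $\Gamma$-invariant set meets $D$.*

*Proof.* Let $\rho\in D$, and let $Y$ be the real Zariski closure of $\Gamma\rho$. Zariski closure preserves the dimension of a semialgebraic set, so we must show that $\dim Y\ge\dim X^s$. Inner automorphisms conjugate $\rho$ by a dense subgroup of $G$. Hence $\overline{\Gamma\rho}$ and $Y$ are $G$-invariant.

Let $Y_0$ be the set of points near which $Y$ is a $C^2$ submanifold of dimension $\dim Y$. Its complement in $Y$ is invariant and semialgebraic of smaller dimension. So $\rho\in Y_0$. Put $N=(Y_0\cap X^\circ)/G$.

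*Step 1: the tangent spaces of $N$.* By Lemma 3.2, the function
$$\mathrm{Vol}_\sigma(N)=\int_N \exp\big(h_{T_yN}(\sigma)\big)\,d\mathrm{vol}_{\sigma_0}(y)$$
is finite. Its logarithm is plurisubharmonic, Lipschitz and $\mathrm{Mod}$-invariant. By Lemma 2.4 it is constant.

By (†), $\exp h_{T_yN}$ is pluriharmonic for almost every $y$, and then for every $y$ by continuity. Since $h_{T_yN}$ is plurisubharmonic, it must be constant. Proposition 2.3 now gives
$$T_yN=H^1(\mathfrak k_y)$$
for a $G$-submodule $\mathfrak k_y\subset\mathfrak g$. It remains to show that $\mathfrak k_\rho=\mathfrak g$.

*Step 2: $\mathfrak k_\rho$ contains $[\mathfrak g,\mathfrak g]$.* Let $V$ be a minimal $G$-invariant ideal of $[\mathfrak g,\mathfrak g]$. At each $y$, either $V\subset\mathfrak k_y$ or $V\perp\mathfrak k_y$. Both conditions are closed. So the second holds on a $\Gamma$-invariant union of components of $Y_0\cap X^\circ$, and these components are finite in number.

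On these components $[\mathfrak k_y,V]=0$. The character of $\mathrm{Ad}_V\circ y$ therefore has zero derivative and is locally constant. If $\rho$ lay in one of them, the conjugacy class of $\mathrm{Ad}_V\circ\rho$ would have finite orbit. By the theorem of Landesman–Litt its image would be finite. But its image is dense in the infinite group $\mathrm{Ad}_V(G)$.

Hence $\mathfrak k_\rho=[\mathfrak g,\mathfrak g]\oplus\mathfrak z'$ for some $\mathfrak z'\subset\mathfrak z$.

*Step 3: $\mathfrak z'=\mathfrak z$.* Let $\mathcal B$ be the set of $\gamma\in\mathcal S$ that act trivially on $\mathfrak z$ and have $c_\gamma|_{\mathfrak z}$ injective. It is nonempty by Lemma 3.4. It depends only on the action of $\pi$ on $\mathfrak z$, and this action has finite $\Gamma$-orbit.

Apply Propositions 2.5 and 2.3 to counting measure on that orbit. They show that $\sum_{\gamma\in\mathcal B}c_\gamma(\mathfrak z)$ is $H^1$ of a submodule of $\mathfrak z$. By injectivity of $c_\gamma$, this submodule is $\mathfrak z$. Thus
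$$\sum_{\gamma\in\mathcal B}c_\gamma(\mathfrak z)=H^1(\mathfrak z).\tag{4.1}$$

By (3.2), $c_\gamma(\mathfrak s_\gamma)\subset T_\rho N$. So for $\gamma\in\mathcal B$, the projection of $\mathfrak s_\gamma$ to $\mathfrak z$ lies in $\mathfrak z'$. In $G/[G^0,G^0]$, the images of these tori $\exp\mathfrak s_\gamma$ and of their conjugates generate a normal torus. Its Lie algebra lies in $\mathfrak z'$.

Let $G'$ be the quotient by this torus, and let $\rho':\pi\to G'$ be the induced representation. The identity component of $G'$ is a torus $T=\Lambda\otimes\mathbb R/\mathbb Z$. We regard its Lie algebra $\mathfrak t$ as a summand of $\mathfrak z$. Every $\rho'(\gamma)$ with $\gamma\in\mathcal B$ has finite order.

Suppose $T\ne1$, and put $\pi'=\rho'^{-1}(T)$. The group $\rho'(\pi')$ is finitely generated and dense in $T$, so it has an element of infinite order. Choose an additive, discontinuous map $\ell:\mathbb R/\mathbb Z\to\mathbb R$ such that $1\otimes\ell:T\to\mathfrak t$ does not kill this element. Then $(1\otimes\ell)\circ\rho'|_{\pi'}$ is a nonzero element $v$ of
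$$\mathrm{Hom}(\pi',\mathfrak t)^\pi=H^1(\pi;\mathfrak t).$$
It vanishes on a positive power of each $\gamma\in\mathcal B$. So $p_\gamma v=0$ for all these curves, which contradicts (4.1). Hence $T=1$ and $\mathfrak z'=\mathfrak z$. ∎

## 5. Twists span and are irreducible

For a finite set $S\subset\mathcal S$, let $O_S$ be the set of $y\in X^\circ$ with the following three properties.

- **(a)** $S\subset\mathcal C(y)$.
- **(b)** $\sum_{\gamma\in S}c_\gamma(\mathfrak t_\gamma)=H^1(\mathfrak g_y)$.
- **(c)** Suppose that symmetric endomorphisms $A_\gamma$ of $\mathfrak t_\gamma$ satisfy
$$\omega(c_\gamma A_\gamma\xi,\ c_\delta\eta)=\omega(c_\gamma\xi,\ c_\delta A_\delta\eta)\tag{5.1}$$
for all $\gamma,\delta\in S$, $\xi\in\mathfrak t_\gamma$ and $\eta\in\mathfrak t_\delta$. Then they are the restrictions of a single symmetric $A\in\mathrm{End}_G(\mathfrak g)$.

Every symmetric $A\in\mathrm{End}_G(\mathfrak g)$ gives a solution of (5.1). By (3.1), distinct $A$ give distinct solutions. So (c) says that a linear system, depending algebraically on $y$, has a solution space of the least possible dimension. Hence $O_S$ is Zariski open in $X^\circ$. By Noetherianity, the $\Gamma$-invariant set $O=\bigcup_SO_S$ is semialgebraic.

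When (a) and (b) hold, a solution of (5.1) determines an endomorphism $\hat A$ of $H^1(\mathfrak g_y)$ by $\hat Ac_\gamma=c_\gamma A_\gamma$. To see that it is well defined, suppose $\sum c_\gamma\xi_\gamma=0$. Then $\sum c_\gamma A_\gamma\xi_\gamma$ is $\omega$-orthogonal to everything, so it vanishes.

The endomorphism $\hat A$ is self-adjoint for $\omega$ and diagonalizable over $\mathbb R$. It determines all the $A_\gamma$. In particular, if $y\in O_S$, then $y\in O_{S'}$ for every finite $S'$ with $S\subset S'\subset\mathcal C(y)$.

**Proposition 5.1.** *$D\subset O$.*

*Proof.* By Proposition 4.1 it suffices to show that $O$ has full $\mu$-measure.

The subspace $\sum_{\gamma\in\mathcal C(y)}c_\gamma(\mathfrak t_\gamma)$ depends measurably and equivariantly on $y$. By Propositions 2.5 and 2.3, it is almost surely $H^1(\mathfrak k)$ for a $G$-submodule $\mathfrak k$. Almost surely there is an admissible $\gamma$. Injectivity of $c_\gamma$ gives $\mathfrak t_\gamma\subset\mathfrak k$, so $\mathfrak k=\mathfrak g$ by (3.1). Thus (a) and (b) hold for some finite $S$.

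Let $\mathcal A(y)$ be the space of solutions of (5.1) indexed by all of $\mathcal C(y)$. It is finite-dimensional, and $\mathrm{tr}\,\hat A^2$ is a positive definite quadratic form on it. Make three random choices:

1. choose $y$ according to $\mu$;
2. choose a standard Gaussian element of $\mathcal A(y)$;
3. choose uniformly an eigenspace $W$ of $\hat A$.

The law of $(y,W)$ is $\Gamma$-invariant. So almost surely every eigenspace of $\hat A$ has the form $H^1(\mathfrak k_\lambda)$, where $\lambda$ is the eigenvalue.

Distinct eigenspaces are $\omega$-orthogonal, and the $\omega$-complement of $H^1(\mathfrak k)$ is $H^1(\mathfrak k^\perp)$. So $\mathfrak g$ is the orthogonal sum of the $\mathfrak k_\lambda$. Thus $\hat A$ comes from a symmetric element of $\mathrm{End}_G(\mathfrak g)$. A proper subspace has Gaussian measure zero. Hence, for almost every $y$, all of $\mathcal A(y)$ comes from $\mathrm{End}_G(\mathfrak g)$.

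Finally, let the finite set $S\subset\mathcal C(y)$ grow. The solution spaces of (5.1) form a decreasing family of subspaces of $\mathrm{End}\,H^1(\mathfrak g_y)$, with intersection $\mathcal A(y)$. They stabilize, so (c) holds for some $S$. ∎

**Lemma 5.2.** *If $\rho\in D$, the spaces $\mathfrak s_\gamma$ with $\gamma\in\mathcal C(\rho)$ generate $\mathfrak g$ as a $G$-module.*

*Proof.* Let $\mathfrak l$ be the submodule they generate. Its central part is spanned by the projections to $\mathfrak z$ of Lie algebras of tori, so it is the Lie algebra of a torus. Hence $\mathfrak l$ is the Lie algebra of a closed connected normal subgroup $L$.

The elements $\rho(\gamma)$ with $\gamma\in\mathcal C(\rho)$ have finite order in $G/L$. By Selberg's lemma these orders all divide some integer $k$. The set
$$\{y\in X^\circ:\ y(\gamma)^k\in L\ \text{ for all }\gamma\in\mathcal C(y)\}$$
is Zariski closed in $X^\circ$, is invariant, and contains $\rho$. By Proposition 4.1 it has positive measure.

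By Lemma 3.4 and (3.3), it contains a point $y$ with an admissible $\gamma$ for which $y(\gamma)$ is generic. Then $\mathfrak g^{y(\gamma)}\subset\mathfrak l$. So $\mathfrak l=\mathfrak g$ by (3.1). ∎

## 6. Proofs of Theorems A and B

We use two kinds of analytic vector fields on $O_S$. The first kind generates conjugation by $G$. The second kind consists of the *twist fields* $Z_{\gamma,\xi}$, for $\gamma\in S$ and $\xi\in\mathfrak g$. The flow of $Z_{\gamma,\xi}$ twists $y$ along $\gamma$ by $\exp(t\xi_y)$, where $\xi_y$ is the projection of $\xi$ to $\mathfrak g^{y(\gamma)}$. By (b), these fields together span the tangent bundle of $O_S$.

### Proof of Theorem A

Let $\rho\in D$, and put $C=\overline{\Gamma\rho}$. This set is $\Gamma\times G$-invariant. By §5, there is a finite $S$ such that $\rho\in O_S$ and the spaces $\mathfrak s_\gamma(\rho)$, $\gamma\in S$, generate $\mathfrak g$ as a $G$-module. Among all $y\in C\cap O_S$ with this generating property, choose one that maximizes
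$$\sum_{\gamma\in S}\dim\mathfrak s_\gamma(y).$$

*Step 1: $y(\gamma)$ is generic for every $\gamma\in S$.* Take $\gamma\in S$ and $\xi\in\mathfrak s_\gamma$. By (3.2), the twists $y_t=y^{\exp t\xi}$ lie in $C$. Apply Lemma 3.3(a) to the arcs $y_t(\delta)$ for $\delta\in S$. For all but countably many small $t$, each $\mathfrak s_\delta(y_t)$ contains a conjugate of $\mathfrak s_\delta(y)+\mathbb R\,p_\delta c_\gamma\xi$.

Maximality forces $p_\delta c_\gamma\xi\in\mathfrak s_\delta(y)$. That is,
$$\omega\big(c_\gamma(\mathfrak s_\gamma),\ c_\delta(\mathfrak t_\delta\cap\mathfrak s_\delta^\perp)\big)=0\qquad(\gamma,\delta\in S).$$
So the orthogonal projections $\mathfrak t_\gamma\to\mathfrak s_\gamma$ solve (5.1). By (c) they are the restrictions of one $A\in\mathrm{End}_G(\mathfrak g)$. The submodule $\ker(A-1)$ contains every $\mathfrak s_\gamma$, so $A=1$. Hence $\mathfrak s_\gamma=\mathfrak t_\gamma$.

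*Step 2: $C$ is a neighbourhood of $\rho$.* Let $C'$ be the set of points of $C\cap O_S$ that are generic on every curve of $S$. It is nonempty by Step 1.

Consider an integral curve in $O_S$ of one of our vector fields, passing through a point of $C'$. It lies in $C$, by (3.2) or by $G$-invariance. By Lemma 3.3(b), all but countably many of its points lie in $C'$. So the local flows preserve the closure of $C'$ in $O_S$.

The fields span the tangent bundle, so this closure contains an open subset of $X^s$. That open set meets $\Gamma\rho$. Hence $\rho$ is an interior point of $C$.

*Step 3: conclusion.* Step 2 applies to every point of $C\cap D$. So $C\cap D$ is open and closed in $D$. By Lemma 3.1, $C$ contains each component of $X^s$ that meets $\Gamma\rho$. Thus $C=\overline{\mathcal U(\rho)}$.

Now let $G$ be connected. By Ramanathan [Ra], each component of $X/G$ is homeomorphic to the irreducible moduli space of semistable $G_{\mathbb C}$-bundles of one topological type. The set $X^s/G$ corresponds to the stable locus, which is nonempty and Zariski open. So $X^s$ meets each component of $X$ in a connected dense set. The group $\Gamma$ preserves the topological type. This proves the last assertion. ∎

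### Proof of Theorem B

The map $\rho\mapsto H_\rho$ is Borel and $\Gamma$-invariant, so it is almost surely constant. We may therefore assume $\nu(D)=1$. We show that *every* finite invariant measure $\nu$ carried by $D$ is a constant multiple of $\mu$ on each component of $X^s$. This gives the classification. Applied to the restrictions of $\mu$ to invariant sets, it also gives the ergodicity statement.

*Step 1: thin sets are $\nu$-null.* Suppose not. Choose an irreducible algebraic set $Y\subset X$ of least dimension with $\nu(Y)>0$. It is thin. Distinct translates of $Y$ have equal measure and meet in null sets, so there are only finitely many. Their union is thin, is invariant, and meets $D$. This contradicts Proposition 4.1.

*Step 2: $\nu$ is $G$-invariant.* Inner automorphisms act on $\rho$ by conjugation by $\rho(\pi)$. For $\rho\in D$, the image of the lazy simple random walk on $\pi$ equidistributes in $G$. Average a continuous function along this walk and use dominated convergence. This shows that $\nu$ equals its $G$-average.

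*Step 3: $\int Zf\,d\nu=0$ for each twist field $Z=Z_{\gamma,\xi}$ and each $f\in C_c^\infty(O_S)$.* Averaging over the powers of the Dehn twist gives
$$\int Zf\,d\nu=\int\int_{\overline{\langle y(\gamma)\rangle}}(Zf)(y^z)\,dz\,d\nu(y),$$
where $dz$ is Haar probability measure.

If $\gamma$ is not admissible for $y$, no Dehn twist iterate of $y$ lies in $O_S$, and the inner integral is zero. Otherwise $y(\gamma)$ is almost surely generic, by Step 1 and (3.3). Then $\xi_y$ lies in the Lie algebra of $\overline{\langle y(\gamma)\rangle}$. The inner integral vanishes by invariance of Haar measure.

*Step 4: conclusion.* Steps 1–3 also apply to $\mu$. On $O_S$ write $\nu=u\mu$, with $u$ a distribution. By Steps 2 and 3, $u$ is killed by vector fields that span the tangent bundle. So $u$ is a locally constant function on $O$. Since $O\supset D$, Lemma 3.1 shows that $u$ is constant on $U\cap D$ for each component $U$ of $X^s$. ∎

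**Proof of the Corollary.** Only the "only if" part remains. Suppose $H_\rho\ne G$. Then $\dim H_\rho<d$. By the count in Lemma 3.1, the conjugates of $X(H_\rho)$ form a closed invariant thin set. Every component of $X$ meets $X^s$, so this set contains no component. ∎

## 7. Proof of Theorem C

We now assume only the hypotheses of Theorem C. The definitions of $X^\circ$, $M$ and $\mu$ still apply, and so does Lemma 3.2. The set $X^s\setminus X^\circ$ is still null. For $g>d$ this is the count in Lemma 3.1. For $SU(2)$ the same count works because proper closed subgroups have dimension at most one.

**Lemma 7.1.** *There is no $\rho\in X$ with parallel subspaces $W\subset W'\subset H^1(\mathfrak g_\rho)$ such that $\dim W'/W=1$.*

*Proof.* Suppose there is. By Lemma 2.1 and (H2), the first variation of the Hodge pairing between $W$ and $W^\perp$ vanishes at every $\sigma$. So $W^\perp$ is independent of $\sigma$. The same holds for $W'^\perp$.

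Let $v$ span $W'\cap W^\perp$. Lemma 2.1 gives $(v^\sigma,w^\sigma)=0$ for all $w\in W+W'^\perp=v^\perp$. Taking $w=J_\sigma v$ gives $(v^\sigma,v^\sigma)=0$ as well. Hence all sections of $K\otimes E$ take values in the corank-one subbundle orthogonal to $v^\sigma$. By (H2), the norm $|v|_\sigma$ is independent of $\sigma$.

Riemann–Roch and Lemma 2.2(a) give $d(g-1)\le g(d-1)$, that is, $g\le d$. So only the case $G=SU(2)$ remains.

If $\rho$ is reducible, $E$ is a sum of line bundles $L$ of degree zero. Each $K\otimes L$ has a nonzero section. So the sections of $K\otimes E$ span the generic fibre, a contradiction.

Let $\rho$ be irreducible, and let $\gamma$ be any simple closed curve. If $\sigma$ contains an annulus of modulus $R$ around $\gamma$, then $|v|^2_\sigma\ge R\,|p_\gamma v|^2$. Letting $R\to\infty$ gives $p_\gamma v=0$. So $v$ is killed by the differential of $\mathrm{tr}\,\rho(\gamma)$. These differentials span the cotangent space at every irreducible representation [GX]. Hence $v=0$, a contradiction. ∎

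By Proposition 2.5, there is therefore **no nonzero finite $\Gamma$-invariant measure on triples $(\rho,\ W\subset W')$ with $\dim W'/W=1$.**

Suppose that $f_n\in L^2_0(\mathcal X)$ are almost invariant unit vectors. By ergodicity [PiX], $f_n\to0$ weakly. Lift the $f_n$ to $X$, and put $\nu_n=|f_n|^2\mu$. These probability measures are almost invariant in total variation. After passing to a subsequence, they converge weakly to an invariant probability measure $\nu$ on the compact space $X$.

*Case 1: $\nu(X\setminus X^\circ)>0$.* Repeatedly remove the top-dimensional smooth part of $X\setminus X^\circ$. This writes it as a finite union of $\Gamma\times G$-invariant locally closed $C^2$ submanifolds. Choose one of them, $Y$, with $\nu(Y)>0$.

In the manifold $G^{2g}\setminus(\overline Y\setminus Y)$, blow up $Y$, replacing it by its projectivized normal bundle. Let $\tilde X$ be the closure of $X\setminus\overline Y$ in the blow-up. The group $\Gamma$ acts on $\tilde X$ by homeomorphisms. The projection $\tilde X\to X\setminus(\overline Y\setminus Y)$ is proper.

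Since $\nu_n(\overline Y)=0$, each $\nu_n$ lifts to $\tilde X$. Any vague limit of these lifts is invariant. By properness, it gives mass $\nu(Y)>0$ to the preimage of $Y$.

A point of $\tilde X$ over $y\in Y$ is a line in $T_yG^{2g}/T_yY$. Because $q$ is constant on $X$, this line lies in $Z^1(\pi,\mathfrak g_y)/T_yY$. Because $Y$ is $G$-invariant, $T_yY$ contains the coboundaries. So the point is a pair $W\subset W'$ in $H^1(\mathfrak g_y)$ with $\dim W'/W=1$. We have produced a forbidden measure.

*Case 2: $\nu(X^\circ)=1$.* The $f_n$ tend weakly to zero in $L^2(M)$. So a subsequence has a microlocal defect measure [Ge]. This is a positive measure $m$ on the cosphere bundle $S^*M$ such that
$$\langle Pf_n,f_n\rangle\to\int\mathrm{symb}(P)\,dm$$
for every compactly supported classical pseudodifferential operator $P$ of order zero.

Taking multiplication operators shows that $m$ projects to the image of $\nu$ in $M$. So $m$ has mass one. Principal symbols transform naturally under diffeomorphisms, and the $f_n$ are almost invariant. So $m$ is $\mathrm{Mod}$-invariant.

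Through $\omega$, a cotangent direction determines a line $W'\subset H^1(\mathfrak g_y)$. Lift to $X^\circ$ using Haar measure on $G$, and take $W=0$. This again produces a forbidden measure. ∎
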